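\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\O{\mathcal O}
\def\M{\mathcal M}
\def\W{\mathcal W}
\def\X{\mathcal X}
\def\p{\partial}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Moduli of del Pezzo manifolds of degree one and two]
{Compact moduli spaces of del Pezzo manifolds of degree one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Gromov--Hausdorff compactification of the moduli space of
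K\"ahler--Einstein del Pezzo manifolds of degree one and two in every
dimension $n\ge3$. It is the projective spectrum of an explicit ring of
invariants, and every limit is a weighted complete intersection of
codimension at most two. In particular all these manifolds are K-stable.
Together with the known results in degree three and four, this extends the
theorem of Odaka--Spotti--Sun from surfaces to all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{del Pezzo manifold} of dimension $n$ and degree $d$ is a Fano
manifold with $-K_X\sim(n-1)L$ and $L^n=d$. Let $M^{GH}_{n,d}$ be the
Gromov--Hausdorff compactification of the moduli space of those which are
K\"ahler--Einstein, where the convergence remembers the complex structure.
There are moduli only for $d\le4$. Odaka, Spotti and Sun \cite{OSS}
identified the four spaces $M^{GH}_{2,d}$ with explicit algebraic moduli
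spaces. For $d=3,4$ their theorem is now known in all dimensions. This paper
treats $d=1,2$, where the answer is not the classical GIT quotient even for
surfaces.

Fix $n\ge3$ and $d\in\{1,2\}$, and put $b=4-d$. Let
\[
S=\C[x_1,\dots,x_{n+d-1},z_1,\dots,z_{3-d}],\qquad \deg x_i=1,\quad\deg z_j=2,
\]
and $\W=S_2\oplus S_{2b}$. A coprime pair $(Q,F)\in\W$ defines
\[
X_{Q,F}=\{Q=0,\ w^2=F\}\subset\P(1^{n+d-1},2^{3-d},b).
\]
If $Q$ is the last variable $z_j$, this is a quartic in $\P(1^{n+1},2)$ or a
sextic in $\P(1^n,2,3)$. All del Pezzo manifolds of degree $d$ arise in this
way. Let $G$ be the group acting on $\W$ generated by $SL_{n+d-1}$ and
$SL_{3-d}$, the substitutions $z_j\mapsto z_j+p_j(x)$ with $p_j$ quadratic,
and the maps $F\mapsto F+HQ$ with $H\in S_{2b-2}$. Let $I_m$ be the space of
$G$-invariant polynomials on $\W$ of degree $(n+3)m$ in $Q$ and $(n+1)m$ in
$F$. We set
\[
M_{n,d}=\Proj\bigoplus_{m\ge0}I_m ,
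\]
and call $(Q,F)$ \emph{semistable} if some element of some $I_m$, $m>0$, is
non-zero at it.

\begin{thm}\label{MT}
Let $n\ge3$ and $d\in\{1,2\}$.
\begin{enumerate}
\item $M_{n,d}$ is a normal projective variety, isomorphic to the K-moduli
space of del Pezzo $n$-folds of degree $d$. There is a homeomorphism
$M^{GH}_{n,d}\to M_{n,d}$ which sends a limit of the form $X_{Q,F}$ to the
class of $(Q,F)$. The K-moduli stack is smooth.
\item A coprime pair $(Q,F)$ is semistable if and only if $X_{Q,F}$ is a
K-semistable $\Q$-Fano variety with anticanonical polarization $\O(n-1)$.
\item Every del Pezzo manifold of dimension $n$ and degree $d$ is K-stable,
and hence admits a K\"ahler--Einstein metric.
\end{enumerate}
\end{thm}

The main step is the classification of the limits. Below, $q$ is a quadratic
form of rank at least $(n+3)/2$.

\begin{thm}\label{class}
Every variety parametrized by $M^{GH}_{n,2}$ has one of the forms
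\begin{itemize}
\item[(2a)] $w^2=f_4(x)$ in $\P(1^{n+1},2)$;
\item[(2b)] $q(x)=0$, $w^2=z^2+f_4(x)$ in $\P(1^{n+1},2,2)$.
\end{itemize}
Every variety parametrized by $M^{GH}_{n,1}$ has one of the forms
\begin{itemize}
\item[(1a)] $w^2=f_6(x,z)$ in $\P(1^n,2,3)$;
\item[(1b)] $q(x)=0$, $w^2=f_6(x,z_1,z_2)$ in $\P(1^n,2,2,3)$;
\item[(1c)] $X_c\colon\ x_1z=c(x_2,\dots,x_n)$, $w_1w_2=z^3$ in
$\P(1^n,2,3,3)$, with $c$ a cubic form.
\end{itemize}
\end{thm}

The homeomorphism of Theorem \ref{MT} sends $X_c$ to the class of the sextic
$w^2=z^3+(x_1z-c)^2$. All five types occur in every dimension (Example
\ref{examples} and Section \ref{further}). Type (1b) has no analogue for
surfaces, while (1c) generalizes the toric surface $\P^2/\mu_9$ of
\cite{OSS}.

Degree four was settled by Mabuchi--Mukai for surfaces and by Spotti--Sun
\cite{SS} in all dimensions. Degree three was settled for $n=3,4$ in
\cite{LX,Liu}. For all $n$ it follows from \cite{SS} and the volume gap
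theorem \cite{OAI}; there are also proofs by Kong--Shen--Zhao--Zhao and by
Pan--Wu, see the account in \cite[Chapter 2]{KLX}. An algebraic treatment of
degree one surfaces is in \cite{ADLLZ}. The case $(n,d)=(3,2)$ was described
by wall crossing in \cite[\S6.3]{ADL}. We know of no earlier description of
the compactification for $d=2$, $n\ge4$, or for $d=1$, $n\ge3$. Part (3) of
Theorem \ref{MT} was known for threefolds (see \cite{AZ}), and for $d=2$ it
can also be deduced from the K-stability of smooth quartics, proved by
K.~Liu and H.~Xu \cite{KLX}.

The proof has the following steps.
\begin{enumerate}
\item As in \cite{OSS}, the Geiser or Bertini involution passes to a limit
$X$. The invariant part $A$ of the section ring of $X$ has the Hilbert series
of a weighted polynomial ring.
\item Slope semistability shows that the elements of degree one are
algebraically independent, or satisfy a single quadratic relation.
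\item A further relation in low degree produces a derivation of $A$ of
negative degree. K-stability bounds its action on the branch equation, and
this determines $A$.
\item A comparison of CM line bundles identifies the K-moduli space with
$M_{n,d}$.
\end{enumerate}
The route from slope semistability to varieties of minimal degree in Step (2)
is the one taken for cubics in \cite[Chapter 2]{KLX}, where a related argument
is attributed to Kong--Shen--Zhao--Zhao. Cubic relations in the section ring,
and a Hilbert series computation for quadrics of rank four, also appear
there. The main new ingredient here is Step (3).

Section \ref{general} collects general facts on the limits, and Section
\ref{AG} develops the algebraic tools. Sections \ref{two} and \ref{one} prove
Theorem \ref{class}, and Section \ref{moduli} proves Theorem \ref{MT}.
Section \ref{further} contains some further remarks.

\medskip\noindent\textbf{Notation.}
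We work over $\C$ and put $N=n+1$. For a finitely generated graded domain $B$
of dimension $k$, we write $H_B(\tau)$ for its Hilbert series and
$e(B)=\lim_{\tau\to1}(1-\tau)^kH_B(\tau)$ for its multiplicity. A form on a
normal variety is \emph{regular} if it is regular in codimension one. For a
valuation $v$ and a top form $\Omega$, $v(\Omega)$ is the logarithmic order.
For $v=\ord_E$ this is one plus the order of vanishing along $E$.

\section{General results on Gromov--Hausdorff limits}\label{general}

\subsection{Background}
Let $\M$ be the closure, in the K-moduli stack, of the locus of K-semistable
del Pezzo manifolds of dimension $n$ and degree $d$. We use the following
results.
\begin{itemize}
\item[(K1)] $\M=[Z/PGL]$ for a locally closed subscheme $Z$ of a Hilbert
scheme of pluri-anticanonical embeddings. It has a projective good moduli
space $M$, on which the CM $\Q$-line bundle $\lambda$ is ample.
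K-semistability and K-stability are open conditions \cite{LXZ,Xu}.
\item[(K2)] Forgetting the metric gives a homeomorphism from $M^{GH}_{n,d}$ to
$M$. Thus the limits are the K-polystable members of $\M$ \cite{LWX,Od}. Their
automorphism groups are reductive \cite{Xu}.
\item[(K3)] K-polystability passes in both directions through crepant finite
Galois covers of log Fano pairs \cite{LZ,Zh}.
\item[(K4)] On a K-semistable $\Q$-Fano variety, every divisorial valuation
$v$ satisfies $a_X(v)\ge S_{-K_X}(v)$, where $a_X$ is the log discrepancy and
$S$ the expected order of vanishing \cite{Xu}. If equality holds and $X$ is
K-polystable, then $v$ is induced by a one-parameter subgroup of $\Aut(X)$
\cite[Theorem 4.1]{BX}.
\end{itemize}

Del Pezzo manifolds of degree $1$ and $2$ have finite automorphism groups. A
Fermat equation $\sum y_i^{a_i}=0$, with exponents $(2,4,\dots,4)$ or
$(2,3,6,\dots,6)$, defines a Galois cover of
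$(\P^n,\sum(1-1/a_i)H_i)$, where the $H_i$ are $n+2$ general hyperplanes.
Since $\sum1/a_i<1+(n+1)/\max a_i$, this pair is K-stable \cite{Fu}. Hence the
general del Pezzo manifold of degree $d$ is K-stable.

\subsection{The section ring}
Until the end of Section \ref{one}, $X$ is a variety parametrized by
$M^{GH}_{n,d}$.

\begin{prop}\label{ring}
There is a Weil divisor $L$ on $X$ with $-K_X\sim(n-1)L$ such that
$R=\bigoplus_mH^0(X,mL)$ has the form $R=A\oplus Aw$, with $w^2=f\in A_{2b}$.
Here $A$ is a normal graded domain of dimension $N$, and
\[
H_A=\frac1{(1-\tau)^{n+1}}\quad(d=2),\qquad
H_A=\frac1{(1-\tau)^n(1-\tau^2)}\quad(d=1).
\]
The canonical module of $A$ is generated by a form $\Omega_A$ of degree
$n-1+b$, and that of $R$ by $\Omega_R=\Omega_A/w$.
\end{prop}

\begin{proof}
By \cite{DS}, $X$ is a limit in a Hilbert scheme of K\"ahler--Einstein
manifolds $X_i$, embedded by orthonormal pluri-anticanonical sections. The
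involution $w\mapsto-w$ of $X_i$ is an isometry, so it acts by a unitary
matrix. After passing to a subsequence and conjugating by unitary matrices,
this matrix is a fixed $\iota$. Choosing a curve in the $\iota$-fixed locus of
the Hilbert scheme, we obtain a $\Q$-Gorenstein smoothing $\X\to T$ of $X$ on
which $\iota$ acts, inducing the given involution on the general fibre.

After a base change, let $\mathcal L$ be the closure of the divisor $x_1=0$
of the generic fibre. It is $\iota$-invariant, and
$(n-1)\mathcal L\sim-K_\X$ near $X$. The sheaves $\O(m\mathcal L)$ are
Cohen--Macaulay \cite[Corollary 5.25]{KM}, so they restrict to $\O_X(mL)$. By
Kawamata--Viehweg vanishing, $R$ is an $\iota$-equivariant flat limit of the
section rings of the smooth fibres.

Thus $A=R^\iota$ has the stated Hilbert series, and the anti-invariant part
has series $\tau^bH_A$. As $R$ is a domain, the latter is $Aw$. The generator
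$\Omega_R$ has degree $n-1$ and is anti-invariant, as it is on the general
fibre. The ramification formula shows that $w\Omega_R$ generates $\omega_A$.
\end{proof}

\subsection{Two inequalities}
Let $v$ be a $\C^*$-invariant valuation on a graded domain $B$ of dimension
$k$ with $B_1\neq0$. All our valuations are divisorial up to scale. Put
\[
\sigma_B(v)=\lim_{m\to\infty}\frac k{m\dim B_m}\sum_iv(h_i),
\]
where $(h_i)$ is a basis of $B_m$ adapted to $v$. Equivalently, the generating
function of the sums $\sum_iv(h_i)$ is asymptotic to
$e(B)\sigma_B(v)(1-\tau)^{-k-1}$. So $\sigma$ is additive for tensor products.
If $\mathrm{gr}_vB$ is a complete intersection with generators $y_i$ and
relations $P_j$ of weights $p_j$, then
$\sigma_B(v)=\sum v(y_i)/\deg y_i-\sum p_j/\deg P_j$.

On $R_m$ an invariant valuation has the form $v=v_X+cm$, with $v_X$ a
valuation on $X$. We have $v(\Omega_R)=a_X(v_X)+(n-1)c$ and
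$\sigma_R(v)=(n+1)(S_L(v_X)+c)$. Hence (K4) reads
\begin{equation}\label{KR}
\tfrac{n+1}{n-1}\,v(\Omega_R)\ge\sigma_R(v).
\end{equation}
Extending a valuation from $A$ to $R=A\oplus Aw$, we get
\begin{equation}\label{KA}
\tfrac{n+1}{n-1}\bigl(v(\Omega_A)-\tfrac12v(f)\bigr)\ge\sigma_A(v).
\end{equation}

For a $\C^*$-stable subfield $K\subset\Frac R$ of transcendence degree $k$,
let $\Omega(K)_j$ be the space of $k$-forms of $K$ of degree $j$ which are
regular on $\Spec R$.

\begin{lem}\label{slope}
Let $0<k<N$. Then $\Omega(K)_{k-2}=0$. If $\Omega(K)_{k-1}\ne0$ then
$k\ge N/2$. If $\dim\Omega(K)_{k-1}\ge2$ then $k>2N/3$.
\end{lem}

\begin{proof}
Put $\deg D=D\cdot L^{n-1}/L^n$. The cotangent sheaf of $\Spec R$ descends to
the extension $0\to\Omega_X^{[1]}\to\mathcal E\to\O_X\to0$ whose class is
$c_1(L)$. Since $X$ is K\"ahler--Einstein, $\Omega^{[1]}_X$ and $\mathcal E$
are slope semistable \cite[Theorems A and B]{DGP}. Their slopes are
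$-(n-1)/n$ and $-(N-2)/N$.

A non-zero $\eta\in\Omega(K)_j$ with zero divisor $D$ defines a subsheaf of
$\mathcal E$ of rank $k$ with determinant $D-jL$. Therefore
\[
j-\deg D\ge k-2k/N ,
\]
which gives the first two claims. If $\dim\Omega(K)_{k-1}\ge2$, then $D$
contains a member $P$ of a pencil. The Wronskian of the pencil is a section of
$\Omega^{[1]}_X(2P)$, so $\deg P\ge(n-1)/2n\ge1/3$. Hence $k\ge2N/3$. Equality
would force $n=3$ and $3k=8$.
\end{proof}

\section{Algebro-geometric properties of the limits}\label{AG}

We often use the following remark. Let $\theta$ be a top form of a subfield
$K$ of the function field of a normal variety, and let $D$ be a prime divisor
on that variety. If $\ord_D$ is trivial on $K$, then $\theta$ is regular along
$D$. Otherwise $\ord_D|_K$ is a multiple of a divisorial valuation $v$. If
$v(\theta)>0$, then $\theta$ vanishes along $D$ as a logarithmic form. In that
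case $\theta$ and every $\theta\wedge d\log h$ are regular along $D$.

\subsection{The elements of degree one}

\begin{lem}\label{adj}
Let $Y$ be a smooth projective variety of dimension $m$, and let $H$ be big
and base point free. Then $h^0(K_Y+(m+1)H)\ge1$. If $m\ge1$, then
$h^0(K_Y+mH)\ge H^m-1$. If moreover $h^1(\O_Y)=0$ and
$h^0(K_Y+(m-1)H)=0$, then $|H|$ maps $Y$ birationally onto a variety of
minimal degree.
\end{lem}

\begin{proof}
The case $m=0$ is trivial. Otherwise cut by general members of $|H|$ down to
a curve $\Lambda$. By Kawamata--Viehweg vanishing,
\[
H^0(K_Y+(m-1+j)H)\to H^0(K_\Lambda+jH)
\]
is onto for $j\ge1$. This gives the inequalities. If $h^1(\O_Y)=0$, the same
holds for the sections of dimension at least two, and the map is onto for
$j=0$ as well. In the last case $\Lambda$ is therefore rational, and
$h^0(H)=H^m+m$. The assertion follows.
\end{proof}

\begin{prop}\label{linear}
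Either a basis $x$ of $R_1=A_1$ is algebraically independent, or it generates
a ring $B_0=\C[x]/(q)$ with $q$ a quadric of rank at least $(n+3)/2$. In the
second case $K_0=\Frac B_0$ is algebraically closed in $\Frac R$.
\end{prop}

\begin{proof}
Let $U\subset R_1$ be a subspace with an algebraically dependent basis. Let
$K$ be the algebraic closure of $\C(U)$ in $\Frac R$, and $k$ its
transcendence degree. Then $2\le k<N$. Choose a smooth projective model $Y$ of
the degree zero part of $K$ on which $U$ defines a morphism, and let $H$ be
the pull-back of $\O(1)$. Since $X$ is rationally connected, $h^1(\O_Y)=0$.

The total space of $H^{-1}$ is proper over $\Spec\C[U]$, so the rational map
to it from $\Spec R$ is defined in codimension one. Hence
\[
U\subset H^0(H)\subset R_1,\qquad H^0(K_Y+jH)\subset\Omega(K)_j\quad(j\ge1).
\]
If $k\ge3$, Lemma \ref{slope} gives $h^0(K_Y+(k-2)H)=0$. If $k=2$, this holds
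because $Y=\P^1$. By Lemma \ref{adj}, $|H|$ maps $Y$ birationally onto a
variety $W$ of minimal degree, and
\[
\dim\Omega(K)_{k-1}\ge\deg W-1 .
\]
As $U$ is dependent, $\deg W\ge2$, and so $k\ge N/2$. Applying this to the
variables of a quadratic relation, we see that every such relation has rank
at least $N/2+1=(n+3)/2$.

Now take $U=R_1$ and suppose $\deg W\ge3$. Then $W$ is a rational normal
scroll or a cone over the Veronese surface \cite{EH}, so it lies on a quadric
of rank at most four. Thus $N\le6$. On the other hand
$k\le\dim R_1-2\le N-2$, and $k>2N/3$ by Lemma \ref{slope}. This is
impossible. So $W$ is a quadric, and $K=K_0$.
\end{proof}

We call the second alternative the \emph{quadric case}. In it we write
$W=\Proj B_0$, $Y_0=\Spec B_0$ and $k_0=\dim B_0$. The residue form $\eta_0$
generates $\omega_{B_0}$ and has degree $k_0-1$. Since $Y_0$ has canonical
singularities, $v(\eta_0)>0$ for every divisorial $v$ with centre on $Y_0$.

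\begin{lem}\label{poles}
Let $\Gamma\subset Y_0$ be a homogeneous prime divisor. There is a top form
$\theta$ of $K_0$ of degree $k_0-1$ with a simple pole along $\Gamma$, such
that $v(\theta)>0$ for every other divisorial $v$ with centre on $Y_0$. If
$\Gamma$ is not a linear space, there is also such a form of degree $k_0-2$.
\end{lem}

\begin{proof}
Choose a resolution $Y\to W$ on which the strict transform $\Gamma'$ of
$\P(\Gamma)$ is smooth. For $j\ge1$ the residue map
$H^0(K_Y+\Gamma'+jH)\to H^0(K_{\Gamma'}+jH)$ is onto, by Kawamata--Viehweg
vanishing. Apply Lemma \ref{adj} to $\Gamma'$, which has dimension $k_0-2$.
We obtain forms on the total space of $H^{-1}$ whose only pole is a simple
pole along a smooth divisor.
\end{proof}

\begin{prop}\label{closed}
In the quadric case with $d=1$, we have $K_0\cap R=B_0$.
\end{prop}

\begin{proof}
Here $k_0=N-2$. A homogeneous element of $K_0\cap R$ outside $B_0$ has a pole
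along some $\Gamma\subset Y_0$. No prime divisor of $\Spec R$ then dominates
$\Gamma$, so the forms of Lemma \ref{poles} are regular on $\Spec R$. Together
with $\eta_0$ they give $\dim\Omega(K_0)_{k_0-1}\ge2$. By Lemma \ref{slope},
$N-2>2N/3$, that is $N>6$. Then $q$ has rank at least five, so $\Gamma$ is not
linear. Hence $\Omega(K_0)_{k_0-2}\ne0$, contradicting Lemma \ref{slope}.
\end{proof}

\subsection{Derivations of negative degree}
A regular $n$-form $\eta$ on $\Spec A$ defines a derivation of $A$,
\[
\p_\eta h=\frac{\eta\wedge dh}{\Omega_A},
\]
of degree $\deg\eta-\deg\Omega_A$. A derivation of negative degree is locally
nilpotent.

We recall the standard facts on a non-zero locally nilpotent derivation $\p$
of a domain $B$ \cite{Fr}. The kernel is algebraically closed in $B$, and $B$
has transcendence degree one over it. After inverting an element of the
kernel, $B$ becomes a polynomial ring in one variable over the kernel. The
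degree in this variable is $\deg_\p h=\max\{j:\p^jh\ne0\}$. If $\p u=1$, then
$B=(\ker\p)[u]$. The function $v_\p=-\deg_\p$ is a valuation, and
$v_\p(\Omega)=-1$ if $\Omega$ generates $\omega_B$.

The next estimate is a barycentre inequality of the kind used by K.~Fujita to
bound $S$-invariants.

\begin{lem}\label{pyramid}
Let $B$ be a finitely generated graded domain of dimension $k\ge3$, and $\p$ a
non-zero derivation of negative degree. Let $B'\subset\ker\p$ be a finitely
generated graded subring of dimension $k-1$ with $B'_1\ne0$. Then
$\sigma_B(v_\p)\ge-e(B)/e(B')$.
\end{lem}

\begin{proof}
Refine $v_\p$ to a valuation of rank $k-1$ with residue field $\C$ on the
degree zero part of $\Frac B$. Let $\Sigma\subset\mathbb R^{k-1}$ be the
Okounkov body of $B$ \cite{KK}, with first coordinate $\deg_\p\ge0$. Its volume
is $e(B)/(k-1)!$. Its slice at height zero contains the body of $B'$, so has
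volume at least $e(B')/(k-2)!$. The number $-\sigma_B(v_\p)$ is $k$ times the
height of the barycentre of $\Sigma$.

Compare $\Sigma$ with a pyramid having the same base and the same volume. By
Brunn--Minkowski, the $(k-2)$-th root of the volume of the slices of $\Sigma$
is concave. So the slices of $\Sigma$ are first larger and then smaller than
those of the pyramid, and the barycentre of $\Sigma$ is the lower one. The
pyramid has height at most $e(B)/e(B')$, and its barycentre lies at $1/k$ of
its height.
\end{proof}

\begin{lem}\label{square}
Let $\p\neq0$ be a derivation of $A$ of negative degree. Suppose that
$\ker\p$ contains a subring $B'$ as above with $e(B')\ge2e(A)$. Then
$\p^2f\ne0$.
\end{lem}

\begin{proof}
By \eqref{KA} and Lemma \ref{pyramid},
$\frac{n+1}{n-1}(-1+\frac12\deg_\p f)\ge-\frac12$. Hence $\deg_\p f>1$.
\end{proof}

\section{The case of degree two}\label{two}

Let $d=2$. If the $x_i$ are independent, the Hilbert series gives $A=\C[x]$,
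and $X$ has type (2a).

In the quadric case $\dim B_0=n$, and $\p=\p_{\eta_0}$ has degree
$(n-1)-(n+1)=-2$. Since $e(B_0)=2$ and $e(A)=1$, Lemma \ref{square} shows that
$\p^2f$ is a non-zero constant. So $z=\p f\in A_2$ is transcendental over
$B_0$. The ring $B_0[z]$ has Hilbert series $H_A$, and therefore equals $A$.
As $\p f=z$, after rescaling $z$ we have $f=z^2+f_4(x)$. Thus $X$ has type
(2b).

\section{The case of degree one}\label{one}

\subsection{First reductions}
Let $d=1$, so that $e(A)=1/2$ and $\deg\Omega_A=n+2$. Let $B_1\subset A$ be the
subring generated by $A_1$ and $A_2$. If the $x_i$ are independent, it has one
further generator $z$. In the quadric case it has two, $z_1$ and $z_2$. If
$\dim B_1=N$, then $B_1$ is the polynomial ring $\C[x,z]$ or $B_0[z_1,z_2]$. It
then has Hilbert series $H_A$, so $A=B_1$ and $X$ has type (1a) or (1b).

\emph{For the rest of this section we assume $\dim B_1<N$.} In the quadric
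case, every non-zero $z\in\langle z_1,z_2\rangle$ is transcendental over $K_0$
by Propositions \ref{linear} and \ref{closed}. So $\dim B_1=n$ in both cases.
Let $B$ be the algebraic closure of $B_1$ in $A$. Let $V$ be the space of
derivations of $A$ of degree $-2$ which kill $B$. It is non-zero, since it
contains $\p_\eta$ for $\eta=dx_1\wedge\dots\wedge dx_n$ in the first case, and
for $\eta=\eta_0\wedge dz$ in the second.

\begin{lem}\label{threehalves}
If $0\ne\p\in V$, then $\deg_\p f=2$. Every finitely generated graded subring
$B'\subset B$ of dimension $n$ has $e(B')\le3/2$.
\end{lem}

\begin{proof}
We have $\p^2f\in A_2\subset B$, so $\p^3f=0$. The ring $B$ contains $\C[x]$ or
$B_0[z_1]$, which have multiplicity one. So $\p^2f\ne0$ by Lemma \ref{square}.
Comparing the parity of $\deg_\p$, we see that the sum
$B'[f]+B'[f]\,\p f\subset A$ is direct. Hence $1/2\ge2e(B')/6$.
\end{proof}

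\begin{lem}\label{slice}
Suppose that $A$ has a non-zero derivation $\p_0$ of degree $-3$ which kills
$B$. Then
\[
H_B=\frac{1-\tau^3}{(1-\tau)^n(1-\tau^2)},\qquad
R=B[w_1,w_2]/(w_1w_2-F)\quad\text{with }F\in B_6 .
\]
The module $\omega_B$ is generated by the contraction $\Omega_B$ of $\Omega_A$
with $\p_0$, which has degree $n-1$. Every invariant valuation $v$ on $B$
satisfies
\begin{equation}\label{KB}
\tfrac{n+1}{n-1}\,v(\Omega_B)\ge\sigma_B(v)+\tfrac16v(F).
\end{equation}
\end{lem}

\begin{proof}
Since $x_1\p_0\in V$, the element $\p_0^2f$ is a non-zero constant. So
$A=B[u]$, where $u$ is a multiple of $\p_0f$ of degree three, and we may take
$f=u^2+F$. Put $w_1=w+u$ and $w_2=w-u$. Up to a constant,
$\Omega_R=\Omega_B\wedge d\log w_1$.

Extend $v$ to $R\subset B[w_1^{\pm1}]$ monomially, with
$v(w_1)=v(w_2)=v(F)/2$. Then $v(\Omega_R)=v(\Omega_B)$. As a filtered graded
vector space, $R$ is $B\otimes\C[w_1,w_2]/(w_1w_2)$. So
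$\sigma_R(v)=\sigma_B(v)+v(F)/6$, and \eqref{KB} is \eqref{KR}.
\end{proof}

\subsection{Independent elements of degree one}

\begin{prop}\label{Xc}
If the $x_i$ are independent, then $X$ has type {\rm(1c)}.
\end{prop}

\begin{proof}
We have $B_1=\C[x,z]/(P)$ with $\deg P\ge3$, and $e(B_1)=\deg P/2$. By Lemma
\ref{threehalves}, $\deg P=3$. In suitable coordinates
$P=x_1z-c(x_2,\dots,x_n)$ with $c\ne0$.

The form $\eta=d\log x_1\wedge dx_2\wedge\dots\wedge dx_n$ is regular on
$\Spec A$. Indeed, $c$ vanishes on any prime divisor $D\subset\{x_1=0\}$, so
the residue along $D$, a multiple of $dx_2\wedge\dots\wedge dx_n|_D$, is zero.
Lemma \ref{slice} applies to $\p_\eta$, and comparing Hilbert series gives
$B=B_1$.

Let $v$ be the valuation given by the grading of $B$ in which $x_1$ has weight
$1$, $z$ has weight $-1$, and the other variables have weight $0$. Then
$v(\Omega_B)=0$ and $\sigma_B(v)=1/2$. So \eqref{KB} gives $v(F)\le-3$. The
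only sextic monomial of weight at most $-3$ is $z^3$. Hence it occurs in $F$,
and equality holds in \eqref{KB}. By (K4), $X$ is isomorphic to
$\Proj\mathrm{gr}_vR=X_c$.
\end{proof}

\subsection{The quadric case}
It remains to show that the quadric case is incompatible with $\dim B_1=n$.
Let $\p_i\in V$ be the derivation attached to $\eta_0\wedge dz_i$.

For any non-zero $z\in\langle z_1,z_2\rangle$ we have $e(B_0[z])=1$. By Lemma
\ref{threehalves}, $\Frac B$ cannot be a proper extension of $K_0(z)$. So
$z_1$, $z_2$ and $z_1+z_2$ are all coordinates on the same projective line over
$K_0$. They must then have the same pole, and
\[
z_2=rz_1+r',\qquad r,r'\in K_0,\qquad\p_2=r\p_1 .
\]
The function $r$ has degree zero, and it is not constant by Proposition
\ref{closed}.

Put $g=\p_1^2f\ne0$. The elements $g$, $rg$, $r^2g$ are the second derivatives
$\p_i\p_jf$, so they lie in $A_2$. They are linearly independent, and
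$A_2/(B_0)_2$ has dimension two. So some non-trivial combination of them lies
in $B_0$, and hence $g\in K_0$. By Proposition \ref{closed},
\begin{equation}\label{net}
g,\ rg,\ r^2g\in(B_0)_2 .
\end{equation}
The same reasoning shows that
\begin{equation}\label{more}
\rho^2g\in(B_0)_2\quad\text{whenever }\rho\in K_0\text{ and }\rho\,\p_1\in V.
\end{equation}

\begin{lem}
We have $n\ne3$.
\end{lem}

\begin{proof}
Suppose $n=3$, so that $W$ is a smooth conic. Let $P$ be the fibre of
$X\dashrightarrow W$ over a general point $p$. The tangent line at $p$ gives a
member of $|L|$ containing $2P$. So $S_L(P)\ge1/2$, that is
$S_{-K_X}(P)\ge1=a_X(P)$. By (K4), $\ord_P$ is induced by a one-parameter
subgroup of $\Aut(X)$. On $R_1$ its weight filtration is given by the order of
vanishing at $p$, so it acts non-trivially on $W$ and fixes $p$. The image of
$\Aut^0(X)$ in $\Aut(W)=PGL_2$ is connected and reductive, and $p$ is general.
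So the image is all of $PGL_2$.

Thus every vector field on $W$ is induced by a degree zero derivation of $R$.
After averaging, this derivation commutes with the involution. It then
preserves $A$, $B_0$ and the lines spanned by $f$, $\eta_0$ and $\Omega_A$. So
it preserves the span of the $\p_i\p_jf$. By \eqref{net} this span is a
three-dimensional subspace of $(B_0)_2$, which is the irreducible
five-dimensional representation of $\mathfrak{sl}_2$. This is a contradiction.
\end{proof}

From now on $n\ge4$. The rank of $q$ is then at least four, and at least five
if $n\ge6$.

\begin{lem}\label{nothree}
No non-zero derivation of $A$ of degree $-3$ kills $B$, if $n\le5$.
\end{lem}

\begin{proof}
Otherwise Lemma \ref{slice} applies, and $e(B)=3/2$. The formula
$\delta h=\eta_0\wedge dh/\Omega_B$ defines a derivation of $B$ of degree $-1$
with kernel $B_0$. By Lemma \ref{pyramid}, $\sigma_B(v_\delta)\ge-3/4$.

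Let $\nu=\deg_\delta F$. If $\nu>0$, then $\Frac B$ has degree $\nu$ over
$K_0(F)$. So $3/2\ge\nu\,e(B_0[F])=\nu/3$, and $\nu\le4$. Now \eqref{KB} gives
$\frac{n+1}{n-1}\le\frac34+\frac46=\frac{17}{12}$, which is false for $n\le5$.
\end{proof}

Let $\Pi$ be the polar divisor of $r$ on $W$. By \eqref{net},
$2\Pi\le\dv g$. If $q$ has rank at least five, the class group of $W$ is
generated by the hyperplane class, so $\Pi$ is a hyperplane section. If $q$ has
rank four, the effective classes are generated by the two rulings and $\dv g$
has class $(2,2)$. In that case $\Pi$ is a hyperplane section or a member of a
ruling.

\begin{lem}
$\Pi$ is not a hyperplane section.
\end{lem}

\begin{proof}
Suppose it is. Then $r=-\ell_1/\ell_2$, where the linear forms $\ell_i$ have no
common divisor on $W$. By Proposition \ref{closed},
\[
\ell_1z_1+\ell_2z_2=c\in(B_0)_3 .
\]

We claim that $\p_0=\p_1/\ell_2=-\p_2/\ell_1$ is a derivation of $A$. After a
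general change of the basis $z_1,z_2$, the divisor $\{\ell_2=0\}\subset Y_0$ is
a quadric cone of rank at least three. For rank four this holds because a
pencil of tangent hyperplanes has a fixed component. By inversion of adjunction
$(Y_0,\{\ell_2=0\})$ is plt. So $\eta_0/\ell_2$ is regular along every prime
divisor of $\Spec A$ which does not dominate $\{\ell_2=0\}$. Along the others
$\ell_1$ is a unit. This proves the claim.

By Lemma \ref{nothree}, $n\ge6$. As $\ell_1,\ell_2$ is a regular sequence in
$B_0$, the ring $B_0[z_1,z_2]/(\ell_1z_1+\ell_2z_2-c)$ is a domain. It has the
Hilbert series given in Lemma \ref{slice}, so it equals $B$. Lift $F$ to a
polynomial. Its part of degree three in $z_1,z_2$ is a binary cubic, which has
a zero. So we may choose a new basis in which $z_1^3$ does not occur in $F$,
and coordinates with $\ell_i=x_i$.

Give $x_1$ weight $1$, $z_1$ weight $-1$, and the other variables weight $0$.
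The initial forms of the two relations are
\[
q|_{x_1=0}\qquad\text{and}\qquad x_1z_1+x_2z_2-c|_{x_1=0}.
\]
The first has rank at least three, so the two generate a prime ideal. Thus the
weights define a valuation $v$ with $\sigma_B(v)=1/2$. It is the monomial
extension of $\ord_{x_1}$ to $K_0(z_2)$ with $v(z_2)=0$. Since
$\Omega_B=\pm\eta_0\wedge dz_2/x_1$, we have $v(\Omega_B)=0$. Finally
$v(F)\ge-2$. This contradicts \eqref{KB}.
\end{proof}

We are left with the case where $n\in\{4,5\}$, $q$ has rank four, and $\Pi$
belongs to a ruling. Let $P=\C[s_1,s_2,t_1,t_2]$, with a further variable $x_5$
if $n=5$. Give $s_i,t_j,x_5$ the \emph{weights} $1,-1,0$ and the degrees
$0,1,1$. Then $B_0$ is the weight zero part of $P$. It is generated by the
$x_{ij}=s_it_j$ and $x_5$, and we may assume $r=s_2/s_1$.

The elements $t_j(s_1z_2-s_2z_1)$ lie in $K_0\cap A=B_0$. So $s_1z_2-s_2z_1$ is
an element of $P$ of weight one and degree two. After adding elements of
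$(B_0)_2$ to the $z_i$, we may assume that it is zero. Thus
\[
z_i=s_iy,\qquad\p_i=s_i\p',
\]
where $y$ has weight $-1$ and degree two. The ring $B_1$ is the weight zero
part of $P[y]$, and in particular it is normal.

\begin{lem}
In this situation $B=B_1$.
\end{lem}

\begin{proof}
Otherwise an element of $B$ has a pole along a homogeneous prime divisor
$\Gamma$ of $\Spec B_1$. No prime divisor of $\Spec A$ dominates $\Gamma$.

Suppose that $\Gamma$ dominates $Y_0$. It is then defined over $K_0$ by a
homogeneous polynomial $p\in K_0[z_1]$. The form $\eta_0\wedge d\log p$ is
regular along the divisors which dominate $Y_0$, since $p$ is a unit there. It
is regular along the others by the remark opening Section \ref{AG}. It is a
non-zero $n$-form of degree $n-2$, contradicting Lemma \ref{slope}.

So $\Gamma$ is the pull-back of a prime divisor $\Gamma_0\subset Y_0$. Let
$\theta$ be a form given by Lemma \ref{poles} for $\Gamma_0$. Then
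$\theta\wedge dz_i$ is regular on $\Spec A$. Indeed, a divisor $D$ dominating
$\Gamma_0$ does not dominate $\Gamma$. So $z_i|_D$ is algebraic over
$\C(\Gamma_0)$, and the residue along $D$ vanishes. There are three cases.

If $\Gamma_0$ is not linear, we take $\theta$ of degree $n-3$. This gives a
derivation of degree $-3$, contradicting Lemma \ref{nothree}.

If $\Gamma_0$ belongs to the ruling of $\Pi$, we may assume that it is
$\{s_1=0\}$ and that $\theta=r\eta_0$. Then $r^2\p_1=r\p_2\in V$. By
\eqref{more}, $4\Pi\le\dv g$, which is impossible.

Finally, we may assume $\Gamma_0=\{t_1=0\}$ and $\theta=(t_2/t_1)\eta_0$. Then
$\p_0=\p'/t_1$ satisfies $x_{ij}\p_0\in V$ for all $i,j$. So $\p_0$ is regular
along any divisor on which some $x_{ij}$ is a unit. Moreover
$\p_0=\p_2/x_{21}$, and
\[
\eta_0/x_{21}=\pm x_{12}\;d\log x_{11}\wedge d\log x_{12}\wedge d\log x_{21}
\ (\wedge\,dx_5)
\]
is regular along any divisor on which $x_{12}$ vanishes. So $\p_0$ is a
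derivation of $A$ of degree $-3$, again contradicting Lemma \ref{nothree}.
\end{proof}

We can now finish the proof of Theorem \ref{class}. The Hilbert series give
$\dim A_3/B_3=2$. For $u\in A_3$ we have $s_i\p'u\in A_1$, so $\p'$ embeds
$A_3/B_3$ in $\langle t_1,t_2\rangle$. Choose $u_j\in A_3$ with $\p'u_j=t_j$.
The elements $s_i(t_1u_2-t_2u_1)$ lie in $B_4$. So $t_1u_2-t_2u_1$ is a
polynomial in $P[y]$ of degree at most two in $y$.

Let $v$ be the monomial valuation on $\Frac A=K_0(z_1,u_1)$ which is trivial on
$K_0$ and has $v(z_1)=-1$ and $v(u_1)=-2$. Then $v(z_2)=-1$ and $v(u_2)\ge-2$.
Since $\Omega_A=\eta_0\wedge dz_1\wedge du_1/x_{11}$, we have $v(\Omega_A)=-3$.

We now find a basis of $A$. Take a monomial of $P[y]$ of degree $i+c$ in $s$,
degree $i+j$ in $t$ and degree $c$ in $y$, where $i,c,j\ge0$. Write it in one
way as $h\,t_1^{j_1}t_2^{j_2}$ with $h\in B$ and $j_1+j_2=j$, and attach to it
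the element $h\,u_1^{j_1}u_2^{j_2}\in A$. Applying $\p'^{\,j}$ recovers $j!$
times the monomial, so these elements are linearly independent. For $n=4$ they
are counted by
\[
\sum_{i,c,j\ge0}(i+c+1)(i+j+1)\,\tau^{i+2c+3j}=\frac1{(1-\tau)^4(1-\tau^2)}.
\]
For $n=5$ there is a further factor $1/(1-\tau)$. In both cases we get $H_A$,
so the elements form a basis.

The basis element with indices $(i,c,j)$ has $v\ge-(c+2j)$. In degree six this
gives $v(f)\ge-4$. It also gives
\[
\sigma_A(v)\ge-2\iiint_{\mathbb R_{\ge0}^3}(c+2j)(i+c)(i+j)\,
e^{-(i+2c+3j)}\,di\,dc\,dj=-\frac{25}{18}.
\]
By \eqref{KA}, $\frac{n+1}{n-1}\le\frac{25}{18}$. This is false for $n\le5$,
and Theorem \ref{class} is proved. \qed

\section{The moduli spaces}\label{moduli}

\subsection{Deformations}

\begin{prop}\label{smooth}
The stack $\M$ is smooth, and it is a connected component of the K-moduli
stack. In particular $M$ is normal.
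\end{prop}

\begin{proof}
It suffices to show that the K-moduli stack is smooth at each $X$ of Theorem
\ref{class}. We have seen that $R$ is a complete intersection. The divisor $L$
is Cartier wherever the non-zero coordinates have coprime degrees. We claim
that this excludes only finitely many points.

The claim is clear except in type (1b), where we need $f_6(0,z_1,z_2)\ne0$.
For this, apply \eqref{KA} to the weights $v(x_i)=0$, $v(z_j)=-1$. Then
$v(\Omega_A)=-2$ and $\sigma_A(v)=-1$, so $v(f)<-2$, as required.

Let $U\subset X$ be the complement of this finite set. Since $n\ge3$ and $R$ is
Cohen--Macaulay, $H^1(U,mL)=0$ for all $m$. On an infinitesimal deformation of
$U$, the line bundle $L$ extends uniquely as an $(n-1)$-th root of the
anticanonical bundle. Its section ring is then a flat graded deformation of
$R$. Since $X$ has depth at least two, every deformation of $X$ is thus
obtained by deforming the equations of $R$. Such deformations are
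$\Q$-Gorenstein and unobstructed.
\end{proof}

Let $\W^\circ\subset\W$ be the set of coprime pairs. Its complement has
codimension at least two. For $m$ divisible enough, the varieties $X_{Q,F}$
with the line bundles $\O(m)$ form a flat family over $\W^\circ$, and $\O(m)$
is very ample. Let $\W^K\subset\W^\circ$ be the set of pairs whose Hilbert point
lies in $Z$. These are the K-semistable pairs of Theorem \ref{MT}(2). The set
$\W^K$ is locally closed and dense, hence open. We obtain a morphism
$\pi\colon\W^K\to M$.

\begin{lem}
The morphism $\pi$ is surjective.
\end{lem}

\begin{proof}
By Theorem \ref{class} only the points $[X_c]$ need attention. Consider the
family
\[
x_1z-c=tu,\qquad w^2=u^2+z^3 .
\]
Its fibre at $t=0$ is $X_c$. All other fibres are isomorphic to the singular
sextic $w^2=z^3+(x_1z-c)^2$. By openness this sextic is K-semistable, and it
has the same image in $M$ as $X_c$.
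\end{proof}

\subsection{The CM line bundle}
Let $h_1,h_2$ be the hyperplane classes of $\P(S_2)\times\P(S_{2b})$, and let
$L$ be the class of $\O(1)$ on $\Proj S$. The hypersurface $Q=0$ has class
$2L+h_1$. The relative anticanonical class of the family $X_{Q,F}$ is the
pull-back of $(n-1)L-h_1-\frac12h_2$. So the CM class is the push-forward of
\[
-2\bigl((n-1)L-h_1-\tfrac12h_2\bigr)^{n+1}(2L+h_1),
\]
which is
\[
2(n-1)^nL^{n+1}\bigl((n+3)h_1+(n+1)h_2\bigr).
\]
The group $G$ is connected and has no non-trivial characters. Therefore, after
rescaling $\lambda$ by a positive rational number, $I_m$ is the space of
invariant sections of the $m$-th power of the CM line bundle on $\W^\circ$.
Here and below $m$ is sufficiently divisible.

Let $\varrho$ be the following polynomial on $\W$. For $d=2$ it is the
coefficient of $z_1$ in $Q$. For $d=1$ it is the resultant of the binary forms
$Q(0,z)$ and $F(0,z)$. It is irreducible and $G$-invariant, of bidegree $(1,0)$
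or $(3,1)$.

If $\varrho\ne0$, we can use $G$ and scalings to make $Q$ the last variable
$z_j$ and to make $F$ independent of it. For $d=1$ the polynomial $F$ then
contains $z_1^3$. Let $\W^{sm}\subset\{\varrho\ne0\}$ be the locus where
$X_{Q,F}$ is smooth. An isomorphism of del Pezzo manifolds is induced by a
graded automorphism of the coordinate ring. So the isomorphism classes in
$\W^{sm}$ are the orbits of $G\times(\C^*)^2$, where the torus scales $Q$ and
$F$.

\begin{lem}\label{descent}
For every $\Phi\in I_m$ there is a section $\phi\in H^0(M,\lambda^m)$ with
$\pi^*\phi=\Phi$.
\end{lem}

\begin{proof}
The general point of $M$ is smooth and K-stable, so the general fibre of $\pi$
meets $\W^{sm}$ in a single orbit. Hence $\Phi=\pi^*\phi$ for a rational section
$\phi$. Suppose that $\phi$ has a pole. Since $M$ is normal, $1/\phi$ is then
regular and zero at some point. As $\pi$ is surjective, $\Phi$ is not regular at
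a point of $\W^K$, which is absurd.
\end{proof}

\begin{lem}\label{disc}
For some $m>0$ there is $\Phi_0\in I_m$ with $\{\Phi_0\ne0\}=\W^{sm}$.
\end{lem}

\begin{proof}
Introduce a variable $y$ of degree $2b-2$, and let $\Delta$ be the resultant of
the partial derivatives of $F+yQ$. To define it, replace each variable of degree
$k$ by a $k$-th power and take the ordinary resultant. Its zero set is
$G$-invariant, so $\Delta$ is $G$-invariant. The normal form above shows that
$\W^{sm}=\{\varrho\Delta\ne0\}$.

Let $E$ be the product of the degrees of the partial derivatives. The resultant
has degree $E/k$ in an equation of degree $k$. Multiplying $Q$ by a constant
amounts to rescaling $y$ and the equation $\p/\p y$. It follows that $\Delta$
has bidegree
\[
E\Bigl(\frac1{2b-2}+\frac12,\ \frac{n+d-1}{2b-1}+\frac{2-d}{2b-2}\Bigr).
\]
This is proportional to $(3,n+1)$ if $d=2$, and to $(15,4n+5)$ if $d=1$. In both
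cases $(n+3,n+1)$ lies strictly inside the cone spanned by the bidegrees of
$\varrho$ and $\Delta$. Take $\Phi_0=\varrho^i\Delta^j$ with suitable $i,j>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}(3)]
Let $X_0$ be a del Pezzo manifold. Choose a curve germ $(T,0)$ in $\W^{sm}$
through $X_0$ whose general member is K-stable, and let $\X\to T$ be the family
over it. After a base change there is a family $\X'\to T$, equal to $\X$ over
$T\setminus0$, with K-polystable central fibre $X_0'$. Let $\phi_0$ be the
section attached to $\Phi_0$ by Lemma \ref{descent}. It defines sections of the
CM line bundles of $\X$ and $\X'$, and the first does not vanish at $0$.

We recall why a K-semistable filling minimizes the CM degree (see \cite{Ha} for
general results). Let $v=\ord_{X_0}$, let $\alpha$ be its log discrepancy for
the pair $(\X',X_0')$, and let $t$ be a parameter on $T$. Choose a basis
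$s_1,\dots,s_{N_k}$ of $H^0(\X',-kK_{\X'/T})$ over $\O_{T,0}$ such that the
sections $t^{k\alpha-v(s_i)}s_i$ form a basis of $H^0(\X,-kK_{\X/T})$. The
divisor $D=\sum\dv(s_i)/kN_k$ restricts to a basis type divisor on $X_0'$.

By K-semistability \cite{BJ} and inversion of adjunction, there are numbers
$\delta_k\to1$ such that $(\X',X_0'+\delta_kD)$ is log canonical. So
$\delta_kv(D)\le\alpha$, and
\[
\sum_i\bigl(v(s_i)-k\alpha\bigr)\le o(k^{n+1}).
\]
The left side is the degree of $\det H^0(\X,-kK_{\X/T})$ relative to
$\det H^0(\X',-kK_{\X'/T})$. The CM line bundle is a negative multiple of the
leading term of these determinants. Hence the order of $\phi_0$ at $0$ for $\X'$
is at most its order for $\X$. We conclude that $\phi_0([X_0'])\ne0$.

Every point of $\pi^{-1}[X_0']$ therefore lies in $\W^{sm}$. By the proof of the
surjectivity of $\pi$, the variety $X'_0$ is smooth. The smooth equations
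$f_4(x)$, or $z^3+f_4(x)z+f_6(x)$, form an affine variety on which the reductive
group of linear substitutions acts with finite stabilizers. The orbit space is
separated, so $X_0\cong X_0'$. Thus $X_0$ is K-polystable with finite
automorphism group, and so it is K-stable. The metric exists by (K2).
\end{proof}

\subsection{End of the proof}

\begin{exa}\label{examples}
Consider the intersection of two quadrics
$\{\sum y_i^2=\sum c_iy_i^2=0\}\subset\P^{n+2}$. By \cite{SS} it is
K\"ahler--Einstein if each value occurs fewer than $(n+3)/2$ times among the
$c_i$, or if there are two values, each occurring $(n+3)/2$ times.

Divide by the group of even sign changes of the last $b$ coordinates. The
invariants are the other coordinates $x$, the squares of the last $b$
coordinates, and their product $w$. Eliminating one square by the first
equation, we obtain a variety $X_{Q,F}$. In the two cases below the action is
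free in codimension one, so $X_{Q,F}$ is K-polystable by (K3).
\begin{itemize}
\item If the $c_i$ are distinct, then $\varrho\ne0$ and $X_{Q,F}$ is singular.
\item Let the last $b$ of the $c_i$ be zero and the others non-zero and
distinct. For $(n,d)=(3,1)$ take $(c_i)=(1,1,1,0,0,0)$ instead. Then $Q=q(x)$ and
$\varrho=0$, and $X_{Q,F}$ has type (2b) or (1b).
\end{itemize}
\end{exa}

\begin{proof}[Proof of Theorem \ref{MT}(1) and (2)]
The complement of $\W^{sm}$ is the union of $\{\varrho=0\}$ and the closure of
the singular locus in $\{\varrho\neq0\}$. The second set is also irreducible.
Indeed, in the normal form the singular points have $x\ne0$, and being singular
at a given such point is a linear condition on $F$ of constant rank. Both sets
meet $\W^K$ by Example \ref{examples}, and $\W^{sm}\subset\W^K$ by part (3). So
$\W\setminus\W^K$ has codimension at least two.

The pull-back of any section of $\lambda^m$ therefore extends to an element of
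$I_m$. With Lemma \ref{descent} this gives $H^0(M,\lambda^m)=I_m$. Since
$\lambda$ is ample, $M\cong M_{n,d}$. Part (1) now follows from (K2) and
Proposition \ref{smooth}. We also see that every point of $\W^K$ is semistable.

Conversely, let $p\in\W^\circ$ and $\Phi\in I_m$ satisfy $\Phi(p)\ne0$, and write
$\Phi=\pi^*\phi$. The set $\{\phi\ne0\}\subset M$ is affine. Since $M$ is a good
moduli space of $[Z/PGL]$, its preimage $Z_\phi\subset Z$ is affine too.

Choose a neighbourhood $T$ of $p$ in $\W^\circ\cap\{\Phi\ne0\}$ over which the
sections of the polarization can be trivialized. This gives a morphism from $T$
to the Hilbert scheme, which sends $T\cap\W^K$ to $Z_\phi$. Its restriction to
$T\cap\W^K$ extends to a morphism $T\to Z_\phi$, because $Z_\phi$ is affine and
$T\setminus\W^K$ has codimension at least two. The Hilbert scheme is separated,
so the two morphisms agree. Hence $p\in\W^K$.
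\end{proof}

\section{Further discussion}\label{further}

\subsection{Degree two and classical invariants}
Let $d=2$ and $\Phi\in I_m$. Setting $Q=z$ gives an $SL_{n+1}$-invariant $\Psi$
of quartic forms, of degree $(n+1)m$, and
\[
\Phi(sz+q,\,z^2+f)=s^{-(n-1)m}\,\Psi(q^2+s^2f).
\]
So $I_m$ is the space of invariants of quartics of degree $(n+1)m$ which vanish
to order at least $(n-1)m/2$ along the locus of squares. This is the analogue of
the blow-up of the double conic used in \cite{OSS}.

\subsection{The varieties $X_c$}
The variety $X_c$ is the quotient of the cubic $n$-fold $x_1st=c(x_2,\dots,x_n)$
by the action $(s,t)\mapsto(\zeta s,\zeta^{-1}t)$ of $\mu_3$, with $z=st$,
$w_1=s^3$ and $w_2=t^3$. By (K3) and the results on cubics recalled in the
introduction, $X_c$ is K-polystable exactly when this cubic is GIT polystable.
This is the case when $c$ is the Fermat cubic, so type (1c) occurs in every
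dimension. This remark is the only place where those results are used.

\subsection{A remaining question}
Theorem \ref{MT} defines semistability by the non-vanishing of invariants. A
semistable pair satisfies the Hilbert--Mumford inequality for every one-parameter
subgroup of $G$. Since $G$ is not reductive, the converse is not automatic, and
we have not proved it. A proof would give a practical way to list the singular
K-semistable equations in each dimension.

\end{document}
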